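# Coulomb scattering of N infraparticles in the massless Nelson model, at any coupling and without cutoffs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct wave operators for any number of charged particles and photons in the translation-invariant massless Nelson model. There is no infrared cutoff, no ultraviolet cutoff is needed, and the charges are arbitrary. The wave operators contain an explicit soft-photon cloud and Coulomb phase. They are isometric and intertwine space-time translations. The case $N=2$ solves the two-electron problem of Dybalski and Pizzo.

## 1. Introduction

### 1.1 Previous results

A charged particle ("electron") in the massless Nelson model is an infraparticle: it is always accompanied by infinitely many soft photons. Its scattering theory was initiated by Fröhlich [Fr]. To my knowledge, the best previous results are these.

* **One electron.** Pizzo [Pi] constructed scattering states of one electron and photons, at weak coupling and with an ultraviolet cutoff. Beaud, Dybalski and Graf [BDG] simplified the construction. The Pauli–Fierz analogue is in [CFP].
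* **Two particles.** Under the same restrictions, Dybalski and Pizzo treated two infrared-regular particles, called atoms [DP1], and then one atom and one electron [DP4]. They name two electrons as the ultimate goal of their series and leave that case open. Conjectural $N$-electron formulas appear in [Dy].
* **Large coupling, or no ultraviolet cutoff.** Here dressed ground states were known, but infraparticle scattering states were not. See [HHS] for any coupling with a cutoff, [BDP] for weak coupling without a cutoff, and [FHV] for zero momentum without a cutoff.

This paper removes the restrictions on the number of electrons, the coupling and the ultraviolet cutoff.

### 1.2 The model

Let $\mathfrak h=L^2(\mathbb R^3,dk)$ and $\omega=|k|$, and let $y=i\nabla_k$ be the photon position. The Fock space $\mathcal F$ over $\mathfrak h$ has vacuum $|0\rangle$, number operator $\mathcal N$, energy $H_f$ and momentum $P_f$. Put $\Phi(f)=a^*(f)+a(f)$ and $W(f)=e^{a^*(f)-a(f)}$. The symbol $\partial^n$ denotes any derivative of order $n$.

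Particle $j\in\{1,\dots,N\}$ has form factor $v_j=\chi_j/\sqrt{2\omega}$. We assume that $\chi_j$ is real, radial and smooth away from $0$, and that for some $\lambda_j\in\mathbb R$ and $\mu\in(0,\frac18]$,
$$|\partial^n(\chi_j-\lambda_j)|\le C_n\min(|k|^\mu,1)\,|k|^{-n}\qquad(n\ge0).$$
No smallness is assumed. The choice $\chi_j\equiv\lambda_j$ gives the model without cutoffs. The electrons and atoms of [DP4] are also included.

Fix a smooth radial $s:\mathbb R^3\to[0,1]$ with $s=0$ for $|k|\le1$ and $s=1$ for $|k|\ge2$. Put $s_\sigma=s(\cdot/\sigma)$, $s_0=1$ and $v_j^{\sigma,\Lambda}=s_\sigma(1-s_\Lambda)v_j$. On $\mathcal H=L^2(\mathbb R^{3N};\mathcal F)$ let $H_0=-\frac12\Delta_x+H_f$ and
$$H^{\sigma,\Lambda}=H_0+\sum_j\Phi(e^{-ik\cdot x_j}v_j^{\sigma,\Lambda})+\sum_j\mathcal E_j^\Lambda,\qquad \mathcal E_j^\Lambda=\int\frac{(v_j^{0,\Lambda})^2}{\omega+k^2/2}\,dk .$$
The Hamiltonian $H$ is the norm resolvent limit of $H^{0,\Lambda}$ as $\Lambda\to\infty$ (Lemma 2.1). It commutes with the total momentum $P$.

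The one-particle fiber operators are
$$H_j^{\sigma,\Lambda}(p)=\tfrac12(p-P_f)^2+H_f+\Phi(v_j^{\sigma,\Lambda})+\mathcal E_j^\Lambda .$$
Let $E_j^{\sigma,\Lambda}(p)$ be the bottom of the spectrum, and let $E_j=\lim_\Lambda E_j^{0,\Lambda}$. The velocity $V_j=\nabla E_j$ exists almost everywhere. For $p\in\mathbb R^{3N}$ write $E(p)=\sum_jE_j(p_j)$ and $V(p)=(V_j(p_j))_j$. Define
$$\mathcal V=\{u\in\mathbb R^{3N}:\ |u_j|<1,\ u_i\ne u_j\text{ for }i\ne j\},\qquad \mathcal P=\{p:V(p)\in\mathcal V\}.$$
For $|w|<1$ and $u\in\mathcal V$ put
$$f_{j,w}=\frac{(1-s)v_j}{\omega-k\cdot w},\qquad F_u=\sum_jf_{j,u_j}.$$
If $\lambda_j\neq0$, then $f_{j,w}\notin\mathfrak h$.

### 1.3 Results

**Theorem 1 (dressed particles).** Almost every point of $\{|V_j|<1\}$ has a neighbourhood $O$ with the following property. For $p\in O$, small $\sigma>0$ and $\Lambda\ge\sigma^{-12}$, the operator $H_j^{\sigma,\Lambda}(p)$ has a unique normalized ground state $\psi^{\sigma,\Lambda}_{j,p}$ with positive vacuum component. There are unit vectors $\phi_{j,p}$ such that
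$$\big\|W(s_\sigma f_{j,V_j(p)})\psi_{j,p}^{\sigma,\Lambda}-\phi_{j,p}\big\|_{L^2(O;\mathcal F)}\le C\sigma^{1/4}.$$

We now define the asymptotic evolution. Put $\phi_p=\bigotimes_j\phi_{j,p_j}$ and
$$(\mathcal U_tA)(x)=(2\pi)^{-3N/2}\int e^{ip\cdot x-itE(p)}A(p)\,dp .$$
The photon cloud and the Coulomb coefficient are
$$\beta_t(u)=\sum_jf_{j,u_j}\big(e^{-i\omega t}-e^{-itk\cdot u_j}\big)\in\mathfrak h,\qquad 
\gamma(u)=\sum_{i<j}\frac{2\pi^2\lambda_i\lambda_j}{\sqrt{|u_i-u_j|^2-|u_i\times u_j|^2}} .$$

For $t\ge1$ and $x/t\in\mathcal V$, let $\mathcal C_1,\dots,\mathcal C_N$ be the balls about $x_1,\dots,x_N$ whose common radius is one third of the smallest of the numbers $|x_i-x_j|$ $(i\neq j)$ and $t-|x_j|$. Let $\mathcal C_0$ be the rest of $\mathbb R^3$. Identify $\mathcal G=\mathcal F^{\otimes(N+1)}$ with the Fock space over $\mathfrak h^{N+1}$, and put
$$B_{x,t}(e_0,\dots,e_N)=\sum_{j=0}^N1_{\mathcal C_j}(y)e_j,\qquad S_{x,t}=e^{-itH_f}\otimes\bigotimes_{j\ge1}e^{-ix_j\cdot P_f},\qquad G_{x,t}=\Gamma(B_{x,t})S_{x,t}.$$
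Thus $G_{x,t}:\mathcal G\to\mathcal F$ places the $j$-th factor around $x_j$ and the free radiation elsewhere. Define a contraction $J_t:L^2(\mathcal P;\mathcal F)\to\mathcal H$ by
$$(J_t\Theta)(x)=1_{\mathcal V}(x/t)\,e^{i\gamma(x/t)\log t}\,W(\beta_t(x/t))\,G_{x,t}\,\mathcal U_t[\Theta(p)\otimes\phi_p](x).$$
Put $J_{-t}=\mathcal TJ_t\mathcal T$, where $\mathcal T$ is complex conjugation in the position representation of particles and photons.

**Theorem 2 (wave operators).** The limits $\Omega_\pm=\operatorname*{s-lim}_{t\to\pm\infty}e^{iHt}J_t$ exist and have the following properties.

**(a)** They are isometries from $L^2(\mathcal P;\mathcal F)$ into $\mathcal H$.

**(b)** For bounded continuous $\zeta$, $\ e^{iHt}\zeta(x/t)e^{-iHt}\Omega_\pm\to\Omega_\pm\zeta(V(p))$ strongly as $t\to\pm\infty$.

**(c)** For $g\in C_c^\infty(\mathbb R^3\setminus0)$, strongly as $t\to\pm\infty$,
$$e^{iHt}W(e^{-i\omega t}g)e^{-iHt}\,\Omega_\pm\to\Omega_\pm\, e^{-2i\operatorname{Im}\langle g,F_{V(p)}\rangle}W(g).$$
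That is, the asymptotic photon field is $a(k)+F_{V(p)}(k)$.

**(d)** For $r\in\mathbb R$ and $z\in\mathbb R^3$, with $\theta=r\omega+z\cdot k$ and $F=F_{V(p)}$,
$$e^{-i(rH+z\cdot P)}\Omega_\pm=\Omega_\pm\, e^{-i(rE(p)+z\cdot\sum_j p_j)}\,e^{-i\int F^2\sin\theta\,dk}\,W\big((e^{-i\theta}-1)F\big)\Gamma(e^{-i\theta}).$$
The group on the right has generators $\sum_j(E_j(p_j),p_j)+\int(\omega,k)(a+F)^*(a+F)\,dk$.

In particular, $\Omega_+^*\Omega_-$ is an infrared-finite scattering operator that conserves energy and momentum. Since $J_t$ commutes with permutations of particles having equal $\chi_j$, the theorem restricts to bosons and fermions. Asymptotic completeness is not claimed.

The set $\mathcal P$ is large at every coupling. By Lemma 2.2(c), $V^{-1}(U)$ has positive measure for every nonempty open $U\subset\mathcal V$, and $|V_j(p_j)|<1$ for almost all $|p_j|<1$. Since $V_j(p_j)$ is parallel to $p_j$, requiring distinct velocities excludes only a null set and configurations with two particles at rest.

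### 1.4 Method

At time $T$ we split the field at the slow cutoff $\sigma=T^{-1+\delta}$. Above $\sigma$, each particle carries a cloud of radius about $\sigma^{-1}\ll T$. These clouds can be combined by a contraction, which avoids the losses $\sigma^{-C\lambda^2}$ that occur in [DP4]. Below $\sigma$, the particles act as classical sources. This needs only regularity in $L^2(dp)$, which comes from concavity and a spectral gap of order $\sigma$. A positivity argument provides that gap at any coupling.

Several tools are borrowed:

* the pull-through formula and the positive cone [Fr];
* induction over infrared scales [Pi];
* the use of almost-everywhere second derivatives of $E$ in place of weak coupling [HHS];
* partitions of unity in Fock space [DG];
* the form of the one-particle cloud [BDG], and modifiers depending on $x/t$ [Ya].

## 2. The Hamiltonian and the energy

We use the standard identities
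$$W(f)W(g)=e^{-i\operatorname{Im}\langle f,g\rangle}W(f+g),\qquad W(f)^*a(k)W(f)=a(k)+f(k),$$
$$W(f)^*\,i\partial W(f)=\Phi(i\partial f)+\operatorname{Re}\langle f,i\partial f\rangle. \tag{2.1}$$
We also use $\|a(f)\xi\|\le\|\omega^{-1/2}f\|\|H_f^{1/2}\xi\|$, and the fact that $\|\Phi(f)\xi\|$ and $\|(W(f)-1)\xi\|$ are at most $2\|a(f)\xi\|+\|f\|\|\xi\|$. If $BB^*=1$, then
$$W(f)\Gamma(B)=\Gamma(B)W(B^*f),\qquad \Phi(f)\Gamma(B)=\Gamma(B)\Phi(B^*f).\tag{2.2}$$

The next lemma is a quantitative form of Nelson's theorem [Ne]. Part (a) uses the commutator trick of [LY].

**Lemma 2.1.** Uniformly in $0\le\sigma\le\frac14$ and $\Lambda'\ge\Lambda\ge2$:

(a) $\pm(H^{\sigma,\Lambda}-H_0)\le\varepsilon H_0+C_\varepsilon\log\Lambda$ for every $\varepsilon>0$.

(b) There is $c_*$ with $H^{\sigma,\Lambda}+c_*\ge1$, and $R_\Lambda=(H^{\sigma,\Lambda}+c_*)^{-1}$ satisfies $\|R_\Lambda-R_{\Lambda'}\|\le C\Lambda^{-1/3}$. The limit $R_\infty$ is the resolvent of a self-adjoint operator.

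The same holds for the fiber operators, uniformly in $p$.

*Proof.* (a) The counterterms are $O(\log\Lambda)$. The part $|k|\le K$ of the interaction is bounded by $\varepsilon H_f+CK/\varepsilon$. For the rest put $b=1_{|k|>K}\,k\,v_j^{\sigma,\Lambda}/k^2$. This part of the interaction is $\nabla_{x_j}\cdot\Phi(ie^{-ik\cdot x_j}b)$, so its form is at most
$$2\|\nabla_{x_j}\Psi\|\big(2\|\omega^{-1/2}b\|\,\|H_f^{1/2}\Psi\|+\|b\|\,\|\Psi\|\big).$$
Here $\|\omega^{-1/2}b\|^2\le C/K$ and $\|b\|^2\le C\log\Lambda$. Take $K$ large.

(b) First let $\Lambda'\le2\Lambda$. Put
$$b_j=-\frac{v_j^{\sigma,\Lambda'}-v_j^{\sigma,\Lambda}}{\omega+k^2/2},\qquad c_j=ke^{-ik\cdot x_j}b_j,\qquad U=W\Big(\sum_je^{-ik\cdot x_j}b_j\Big).$$
With $\hat p_j=-i\nabla_{x_j}$, (2.1) and parity give $U^*\hat p_jU=\hat p_j-\Phi(c_j)$. After normal ordering, the terms linear in the field alone cancel. The diagonal constants cancel the change of the counterterms. What remains is
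$$U^*H^{\sigma,\Lambda'}U-H^{\sigma,\Lambda}=\sum_j\Big[\tfrac12{:}\Phi(c_j)^2{:}-a^*(c_j)\cdot\hat p_j-\hat p_j\cdot a(c_j)\Big]+\sum_{i\ne j}\int(\omega b_i+2v_i^{\sigma,\Lambda'})b_j\cos\big(k\cdot(x_i-x_j)\big)dk.$$
We have $\|c_j\|\le C$ and $\|\omega^{-1/2}c_j\|\le C\Lambda^{-1/2}$. Angular integration bounds the last integral by $C/(\Lambda|x_i-x_j|)$. Hardy's inequality and (a) give
$$\pm(U^*H^{\sigma,\Lambda'}U-H^{\sigma,\Lambda})\le C\Lambda^{-1/2}(H^{\sigma,\Lambda}+C\log\Lambda).$$
The bottom of the spectrum is $O(\log\Lambda)$ by (a), so it changes by $O(\Lambda^{-1/2}\log\Lambda)$. Dyadic summation yields $c_*$.

For large $\Lambda$, inverting the form inequality gives $\|U^*R_{\Lambda'}U-R_\Lambda\|\le C\Lambda^{-1/2}\log\Lambda$. Also $\|(U-1)R_\Lambda\|\le C\Lambda^{-1}\log\Lambda$. Dyadic summation gives the stated rate.

Finally, suppose $R_\infty\Psi=0$. For $\Psi'\in D(H_0)$,
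$$|\langle\Psi',\Psi\rangle|^2\le\langle\Psi',R_\Lambda^{-1}\Psi'\rangle\langle\Psi,R_\Lambda\Psi\rangle=O(\Lambda^{-1/3}\log\Lambda),$$
so $\Psi=0$. The fiber estimates follow from the case $N=1$ by direct integral decomposition and continuity in $p$. The injectivity argument is the same. ∎

In the rest of this section and in Section 3 we consider one particle and drop the index $j$.

**Lemma 2.2.** Let $e$ be $E^{\sigma,\Lambda}$ or $E$.

(a) The function $e$ is radial and 1-Lipschitz, and $e-p^2/2$ is concave. We have $|E^{\sigma,\Lambda}-E^{\sigma,\Lambda'}|\le C\langle p\rangle^2\Lambda^{-1/3}$ for $\Lambda'\ge\Lambda$. Moreover $E^{\sigma,\Lambda}\to E$ locally uniformly as $(\sigma,\Lambda)\to(0,\infty)$.

(b) For bounded $O$, $\ \int_O|e(p-q)-e(p)+q\cdot\nabla e(p)|\,dp\le C_O|q|^2$.

(c) $|V(p)|\le|p|$, and $V^{-1}(U)$ has positive measure for every nonempty open subset $U$ of the unit ball.

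*Proof.* (a) Radiality is clear, and $E^{\sigma,\Lambda}-p^2/2$ is an infimum of affine functions. Add to a trial vector one photon whose wave function concentrates at $k$. This gives $E^{\sigma,\Lambda}(p)\le E^{\sigma,\Lambda}(p-k)+|k|$.

By Lemma 2.1, the number $(E^{\sigma,\Lambda}(0)+c_*)^{-1}$ is at least $c/\log\Lambda$, and it changes by at most $C\Lambda^{-1/3}$ when $\Lambda$ increases. It therefore has a uniform positive lower bound. So $E^{\sigma,\Lambda}\le C\langle p\rangle$, and Lemma 2.1(b) gives the rate. Convergence as $\sigma\to0$ at fixed $\Lambda$ follows from $\|\omega^{-1/2}(1-s_\sigma)v\|\to0$.

(b) Call the remainder $\varrho$. By concavity $\varrho\le q^2/2$, so $|\varrho|\le q^2-\varrho$. For a test function $\zeta\ge1_O$,
$$\int\zeta\varrho\,dp=\int_0^1\!\!\int\big(\zeta(p)-\zeta(p+\theta q)\big)\,q\cdot\nabla e(p)\,dp\,d\theta=O(q^2).$$

(c) Gross's inequality $E^{0,\Lambda}(0)\le E^{0,\Lambda}(p)$ [Gr] passes to the limit. With concavity it gives
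$$E(0)\le E(p-V(p))\le E(p)-\tfrac12V(p)^2\le E(0)+\tfrac12\big(p^2-V(p)^2\big).$$

Next, $\frac12(p-P_f)^2+H_f\ge|p|-\frac12$. Lemma 2.1(a) and part (a), with $\Lambda=|p|^7$, give $E(p)/|p|\to1$ as $|p|\to\infty$. So for $|w|<1$ the function $E(p)-w\cdot p$ attains its minimum. At a minimizer, concavity of $E-p^2/2$ forces differentiability, with $V=w$. Finally, $V$ is continuous on its domain, which has full measure. ∎

## 3. One particle at arbitrary coupling

Call $p^0$ *regular* if $E$ has a second-order Taylor expansion at $p^0$ and $u^0=V(p^0)$ satisfies $|u^0|<1$. By Alexandrov's theorem, almost every point of $\{|V|<1\}$ is regular. Fix such a point.

Throughout this section $p$ lies in a small ball about $p^0$, $\sigma$ is small, and $\Lambda\ge\sigma^{-12}$. We suppress $\Lambda$ and write $H_\sigma,E_\sigma,v_\sigma$. Constants do not depend on $p,\sigma,\Lambda$. Smoothness of $v$ is not used here. After conjugating with $\Gamma(-\operatorname{sgn}v)$, where $\operatorname{sgn}0=1$, we may therefore assume $v\le0$.

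### 3.1 Low eigenvectors

Gradients of converging convex functions converge near a point where the limit is differentiable [Ro, Theorem 24.5]. Thus for each $\varepsilon>0$ there is $r\in(0,\varepsilon]$ such that, for small $\sigma$,
$$|\nabla E_\sigma-u^0|\le\varepsilon\quad\text{and}\quad|V-u^0|\le\varepsilon\qquad\text{a.e. on }B(p^0,2r).\tag{3.1}$$
Combine this with the Lipschitz bound and with $E_\sigma\ge-c_*$. We get $c_0\in(0,1)$ such that $E_\sigma(p-k)+|k|\ge E_\sigma(p)+c_0|k|$ for all $k$. Hence
$$H_\sigma\big(p-\textstyle\sum_i k_i\big)+\sum_i|k_i|\ \ge\ E_\sigma(p)+c_0\sum_i|k_i|.\tag{3.2}$$
We choose $c_0$ so that all velocities used below have modulus at most $1-c_0$.

Let $\mathcal F_\tau$ be the Fock space over $\{|k|\ge\tau\}$. Photons $k_i$ below $\sigma$ do not interact, and in their presence $H_\sigma(p)$ acts as the left side of (3.2). So all ground states lie in $\mathcal F_\sigma$. By continuity in $p$, the bottom of the spectrum on $\mathcal F_\sigma$ is $E_\sigma(p)$.

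We use the following HVZ theorem [Mø]. Let $w\in\mathfrak h$, and let $\tilde\omega$ be smooth, radial, convex, strictly positive and equal to $|k|$ for large $|k|$. Let $\tilde E(p)$ be the bottom of the spectrum of $\frac12(p-P_f)^2+d\Gamma(\tilde\omega)+\Phi(w)$. Then the essential spectrum of this operator begins at
$$\inf_{n\ge1,\ k_1,\dots,k_n}\Big[\tilde E\big(p-\textstyle\sum_i k_i\big)+\sum_i\tilde\omega(k_i)\Big].$$
Apply it with $\tilde\omega\ge\max(\omega,3\sigma/4)$ and $\tilde\omega=\omega$ for $|k|\ge\sigma$. By (3.2), the spectrum of $H_\sigma(p)$ on $\mathcal F_\sigma$ is discrete below $E_\sigma(p)+3c_0\sigma/4$.

Call a unit eigenvector $\xi\in\mathcal F_\sigma$ *low* if its eigenvalue $E'$ is at most $E_\sigma(p)+c_0\sigma/2$. Since $H_f\ge\sigma\mathcal N$ on $\mathcal F_\sigma$, iterating the eigenvalue equation shows that $\xi\in D(\mathcal N^n)$ for all $n$. Commuting annihilation operators through $H_\sigma$ gives
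$$\Big(H_\sigma\big(p-\textstyle\sum_i k_i\big)+\sum_i|k_i|-E'\Big)\prod_ia(k_i)\xi=-\sum_iv_\sigma(k_i)\prod_{l\ne i}a(k_l)\xi .$$
By (3.2) and induction on $n$,
$$\|a(k_1)\cdots a(k_n)\xi\|\le\prod_i\frac{2|v_\sigma(k_i)|}{c_0|k_i|}.\tag{3.3}$$
Put $R(k)=(H_\sigma(p-k)+|k|-E')^{-1}$ and $D_u=p-P_f-u$. Then $a(k)\xi=-v_\sigma(k)R(k)\xi$. For $\sigma\le|k|\le1$ this can be rewritten as
$$\big(a(k)+s_\sigma f_u(k)\big)\xi=s_\sigma f_u(k)\,R(k)\big(\tfrac12k^2-k\cdot D_u\big)\xi.\tag{3.4}$$

For $\sigma'<\sigma$ and a common $\Lambda$, use the ground state of each of $H_\sigma,H_{\sigma'}$ as a trial vector for the other. By (3.3), $|E_\sigma-E_{\sigma'}|\le C\sigma$. With Lemma 2.2(a) this gives
$$|E_\sigma-E|\le C\sigma.\tag{3.5}$$

The inequality $H_\sigma(p-q)\ge E_\sigma(p-q)$ reads
$$q\cdot D_{u^0}\le H_\sigma(p)-E_\sigma(p)+\big[E_\sigma(p)-E_\sigma(p-q)-q\cdot u^0\big]+\tfrac12q^2.\tag{3.6}$$
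Put $X_k=H_\sigma(p)-E_\sigma(p)+|k|$. Taking $|q|=r$ in (3.6) and using (3.1), we get
$$\pm k\cdot D_{u^0}\le2\varepsilon X_k\qquad(|k|\le\varepsilon r,\ |p-p^0|<r).\tag{3.7}$$
Now $R(k)^{-1}=X_k-k\cdot u^0-k\cdot D_{u^0}+\frac12k^2-(E'-E_\sigma)$. So (3.7) with $\varepsilon=c_0/8$ gives a fixed $k_0>0$ such that
$$R(k)\le(4/c_0)X_k^{-1}\qquad(\sigma\le|k|\le k_0).\tag{3.8}$$

Define the soft self-energy $\Sigma_\sigma(u)=\int(1-s_\sigma^2)\,vf_u\,dk$. It is $O(\sigma)$, as are its $u$-derivatives.

**Lemma 3.1.** Let $\sigma'/\sigma\in[\frac12,2]$, use a common $\Lambda$, and put $d=(s_\sigma-s_{\sigma'})f_u$. Let $\xi$ be a unit vector in the span of at most two orthogonal low eigenvectors of $H_\sigma$. Then
$$\begin{aligned}&\langle W(d)\xi,(H_{\sigma'}-\Sigma_{\sigma'}(u))W(d)\xi\rangle-\langle\xi,(H_\sigma-\Sigma_\sigma(u))\xi\rangle\\&\qquad=-\operatorname{Re}\int d(k)\,\big\langle k\cdot D_u\xi,\,(2a(k)+d(k))\xi\big\rangle\,dk+O(\sigma^2).\end{aligned}$$

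*Proof.* We have $W(d)^*P_fW(d)=P_f+K$ with $K=\Phi(kd)+\langle d,kd\rangle$. Since $(\omega-k\cdot u)d=v_\sigma-v_{\sigma'}$, the terms linear in the field cancel. The constants sum to $\int(s_\sigma^2-s_{\sigma'}^2)vf_u=\Sigma_{\sigma'}-\Sigma_\sigma$. The left side therefore equals $-\operatorname{Re}\langle D_u\xi,K\xi\rangle+\frac12\|K\xi\|^2$.

By (3.3), $\|K\xi\|\le C\sigma$. Moving $a^*(kd)$ to the other side of the inner product produces the commutator term $\langle a(k^2d)\xi,\xi\rangle=O(\sigma^2)$. ∎

### 3.2 The gap

The HVZ theorem does not exclude excited eigenvalues close to $E_\sigma$. We exclude them now.

**Proposition 3.2.** For $p$ near $p^0$ and small $\sigma$, the eigenvalue $E_\sigma(p)$ is simple. On $\mathcal F_{\sigma/2}$ it is separated from the rest of the spectrum by at least $c_0\sigma/5$. The ground state can be chosen nonnegative, and it then has positive vacuum component.

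*Proof.* Let $\mathrm{gap}_\sigma(p)$ be the difference of the two lowest min-max values on $\mathcal F_\sigma$, for $\Lambda=\sigma^{-12}$. By Lemma 2.1(b), increasing $\Lambda$ moves the low spectrum by only $O(\sigma^4)$.

Order vectors by pointwise comparison of their momentum-space wave functions. Write $H_\sigma=H_{\rm d}-\Phi(|v_\sigma|)$, where $H_{\rm d}$ is a multiplication operator. Averaging $H_\sigma$ with its conjugate by $(-1)^{\mathcal N}$ shows that $H_{\rm d}\ge E_\sigma$. Put
$$\mathsf R=(H_\sigma-E_\sigma+1)^{-1},\qquad \mathsf R_0=(H_{\rm d}-E_\sigma+1)^{-1}.$$
The Neumann series shows that the resolvent preserves positivity far below the spectrum. The resolvent expansion extends this to $\mathsf R$. Iterating $\mathsf R=\mathsf R_0+\mathsf R_0\Phi(|v_\sigma|)\mathsf R$ gives
$$\mathsf R\,\xi\ \ge\ \mathsf R_0\big(\Phi(|v_\sigma|)\mathsf R_0\big)^n\xi\qquad(\xi\ge0,\ n\ge0).\tag{3.9}$$

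**Step 1: $\mathrm{gap}_\sigma(p^0)>c_0\sigma/2$ for all small $\sigma$.**

Suppose not. Then there are two orthogonal real low eigenvectors. By continuity, their real span contains a unit vector $\xi$ whose positive and negative parts satisfy $\|\xi^\pm\|^2=\frac12$. Then
$$4\langle\xi^+,\mathsf R\xi^-\rangle=\langle|\xi|,\mathsf R|\xi|\rangle-\langle\xi,\mathsf R\xi\rangle\le\sigma.\tag{3.10}$$
We contradict this in two stages. First we show that $\xi^+$ and $\xi^-$ have nearly the same soft part. Then we connect their hard parts through the hard vacuum.

By (3.5) and the regularity of $p^0$, the bracket in (3.6) is at most $C(q^2+\sigma)$. Take $|q|=|k|^{1/2}$. For small $|k|\ge\sigma$ this gives $\pm k\cdot D_{u^0}\le C|k|^{1/2}X_k$. Apply (3.4) and (3.8) to both eigenvectors. The result is
$$\|(a(k)+s_\sigma f_{u^0}(k))\xi\|\le C|k|^{-1}.$$

Factor $\mathcal F=\mathcal F_\tau\otimes\mathcal F^{<\tau}$ at a small fixed $\tau$. Let $\varphi=W(-1_{|k|<\tau}s_\sigma f_{u^0})|0\rangle$, which is nonnegative, and let $\xi_>=(1\otimes\langle\varphi|)\xi$. The number operator centred at $\varphi$ dominates $1-|\varphi\rangle\langle\varphi|$, so $\|\xi-\xi_>\otimes\varphi\|^2\le C\tau$. Taking positive and negative parts gives
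$$\|\xi^\pm-\xi_>^\pm\otimes\varphi\|\le C\tau^{1/2}.$$

Let $L=\log(1/\sigma)$. Let $\Pi$ be the indicator of the configurations with $H_f\le L^2$ and at most $\sqrt L$ photons above $\tau$. By Lemma 2.1(a), $\langle\xi,H_f\xi\rangle\le CL$. By (3.3), the expected number of photons with $\tau\le|k|\le L^2$ is $O(\log(L^2/\tau))$. Markov's inequality gives $\|(1-\Pi)\xi\|\to0$ as $\sigma\to0$. Hence
$$\varphi^\pm:=(\langle\xi_>^\pm|\otimes1)\,\Pi\xi^\pm=\tfrac12\varphi+O(\tau^{1/2})+o(1).$$
Fix $\tau$ so that $\langle\varphi^+,\varphi^-\rangle\ge\frac18$ for small $\sigma$.

Let $w=1_{|k|\ge\tau}|v_\sigma|$, and let $P_0$ project onto the vacuum of $\mathcal F_\tau$. The set $\{H_f\le L^2\}$ is preserved by removing photons, and on it $\mathsf R_0\ge(CL^4)^{-1}$. So (3.9) gives
$$\langle\xi^+,\mathsf R\xi^-\rangle\ge(CL^4)^{-n-m-1}\big\langle P_0a(w)^n\Pi\xi^+,\ P_0a(w)^m\Pi\xi^-\big\rangle .$$
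By (3.3), the $n$-photon component of $\xi_>^\pm$ is pointwise at most $2(2/(c_0\tau))^nw^{\otimes n}$. Therefore
$$P_0a(w)^n\Pi\xi^\pm\ \ge\ \tfrac12(c_0\tau/2)^n\,\big(\langle\xi_>^{\pm,(n)}|\otimes1\big)\Pi\xi^\pm .$$
Summing over $n,m\le\sqrt L$ yields
$$\langle\xi^+,\mathsf R\xi^-\rangle\ge e^{-C\sqrt L\log L}\langle\varphi^+,\varphi^-\rangle.$$
Since $\sigma=e^{-L}$, this contradicts (3.10) for small $\sigma$.

**Step 2: propagation to a neighbourhood.**

Fix $\varepsilon$, and take $p,\sigma$ so that (3.7) holds for $|k|\le2\sigma$. In Lemma 3.1 with $u=u^0$, only $|k|\asymp\sigma$ contributes. For such $k$, (3.8) gives
$$\|X_k^{1/2}\xi\|\le C\sigma^{1/2},\qquad\|X_k^{1/2}(2a(k)+d(k))\xi\|\le C\sigma^{-1}.$$
By (3.7), the right side in Lemma 3.1 is therefore $O(\varepsilon\sigma)$, with a constant independent of $\varepsilon$.

Let $\sigma/2\le\sigma'\le\sigma$, and suppose $\mathrm{gap}_{\sigma'}\le c_0\sigma'/2$. Apply Lemma 3.1 to the two lowest eigenvectors of $H_{\sigma'}$. This gives a two-dimensional trial space for $H_\sigma$ on $\mathcal F_{\sigma'}$. By min-max and (3.2),
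$$E_\sigma+\min(\mathrm{gap}_\sigma,c_0\sigma')-\Sigma_\sigma(u^0)\le E_{\sigma'}+\mathrm{gap}_{\sigma'}-\Sigma_{\sigma'}(u^0)+C\varepsilon\sigma .$$
Applied to the ground state of $H_\sigma$, the lemma gives $E_{\sigma'}-\Sigma_{\sigma'}(u^0)\le E_\sigma-\Sigma_\sigma(u^0)+C\varepsilon\sigma$. Adding the two inequalities,
$$\mathrm{gap}_{\sigma'}\ge\min(\mathrm{gap}_\sigma,c_0\sigma')-2C\varepsilon\sigma .$$

Choose $\varepsilon$ with $2C\varepsilon<c_0/4$. Then $\mathrm{gap}_\sigma>c_0\sigma/2$ implies $\mathrm{gap}_{\sigma'}>c_0\sigma/4$ for all $\sigma'\in[\sigma/2,\sigma]$. In particular, the hypothesis reproduces itself at $\sigma/2$. By Step 1 and continuity in $p$, it holds at some small $\sigma_0$ for all $p$ near $p^0$. Induction gives $\mathrm{gap}_\sigma>c_0\sigma/4$ for all $\sigma\le\sigma_0$. The bound on $\mathcal F_{\sigma/2}$ follows from (3.2).

Finally, if $\psi$ is a real ground state, then so is $|\psi|$, because $\mathsf R$ preserves positivity. By (3.3) its photons lie where $v_\sigma\ne0$. So (3.9) shows that its vacuum component is positive. ∎

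### 3.3 Rates in $L^2(dp)$

Let $\psi_\sigma$ be the normalized nonnegative ground state. Let $O$ be a ball about $p^0$ whose closure lies in the neighbourhood of Proposition 3.2.

**Proposition 3.3.** Theorem 1 holds on $O$. Moreover,
$$\|E_\sigma-\Sigma_\sigma(V)-E\|_{L^2(O)}\le C\sigma^{5/4},\qquad \|(H_\sigma-E_\sigma+1)^{1/2}\nabla_p\psi_\sigma\|_{L^2(O)}\le C\sigma^{-1/2}.\tag{3.11}$$

*Proof.* Put $V_\sigma=\nabla E_\sigma$ and $D=D_{V_\sigma}$. Analytic perturbation theory gives $D\psi_\sigma\perp\psi_\sigma$ and
$$\nabla_p\psi_\sigma=-(H_\sigma-E_\sigma)^{-1}D\psi_\sigma,\qquad m_\sigma:=\sum_{i=1}^3\langle D_i\psi_\sigma,(H_\sigma-E_\sigma)^{-1}D_i\psi_\sigma\rangle=\tfrac12(3-\Delta E_\sigma).$$
Since $|V_\sigma|\le1$, the divergence theorem gives $\int_Om_\sigma\le C$. With the gap, this proves the second bound in (3.11).

Lemma 2.2(b) with $|q|=\sigma^{1/2}$, together with (3.5), gives $\|V-V_\sigma\|_{L^1(O)}\le C\sigma^{1/2}$. Hence
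$$\rho_\sigma:=\sigma(1+m_\sigma)+|V-V_\sigma|\qquad\text{satisfies}\qquad\int_O\rho_\sigma\le C\sigma^{1/2}.$$

Apply Lemma 3.1 with $\xi=\psi_\sigma$ and $u=V_\sigma$. By $D\psi_\sigma\perp\psi_\sigma$, (3.4) and (3.8),
$$|\langle k\cdot D\psi_\sigma,(2a(k)+d(k))\psi_\sigma\rangle|\le C|f_u(k)|\,k^2(1+m_\sigma).$$
So the right side in Lemma 3.1 is $O(\sigma^2(1+m_\sigma))$. Put $\hat E_\sigma=E_\sigma-\Sigma_\sigma(V)$ and $o=\langle\psi_{\sigma'},W(d)\psi_\sigma\rangle\in\mathbb R$. The gap of $H_{\sigma'}$ gives
$$\hat E_{\sigma'}+c\sigma(1-o^2)\le\hat E_\sigma+C\sigma\rho_\sigma .$$
The corresponding inequality holds with $\sigma$ and $\sigma'$ exchanged. Therefore
$$\sigma^{-1}|\hat E_\sigma-\hat E_{\sigma'}|+(1-o^2)\le C(\rho_\sigma+\rho_{\sigma'}).$$

If $\sigma'/\sigma$ lies in a small fixed interval around $1$, then (3.3) gives $\|(W(d)-1)\psi_\sigma\|\le\frac12$. Both ground states are nonnegative, so $o\ge-\frac12$. Thus $\|\psi_{\sigma'}-W(d)\psi_\sigma\|^2\le4(1-o^2)$. Replacing $V_\sigma$ by $V$ in $d$ changes $W(d)\psi_\sigma$ by $O(|V-V_\sigma|)$. Weyl operators of real functions commute, so
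$$\|W(s_{\sigma'}f_V)\psi_{\sigma'}-W(s_\sigma f_V)\psi_\sigma\|^2\le C(\rho_\sigma+\rho_{\sigma'}).$$

By Lemma 2.1(b), the gap and positivity, increasing $\Lambda$ changes $\psi_\sigma$ by $O(\sigma^3)$. Summing over a geometric sequence of cutoffs proves Theorem 1. It also gives $\|\hat E_\sigma-E\|_{L^1(O)}\le C\sigma^{3/2}$. Since $|\hat E_\sigma-E|\le C\sigma$, the first bound in (3.11) follows. ∎

## 4. Approximate solutions for $N$ particles

Fix $p^0\in\mathcal P$ with all components regular, and let $u^0=V(p^0)$. Choose $\eta>0$ with $|u_i^0-u_j^0|>20\eta$ for $i\neq j$ and $|u_j^0|<1-10\eta$. Put
$$Q_n=\{u:|u_j-u_j^0|<n\eta\text{ for all }j\}.$$
Let $O$ be a product of balls from Section 3.3, so small that $V\in Q_1$ almost everywhere on $O$. Fix
$$\Theta=h\otimes W(g)|0\rangle,\qquad h\in C_c^\infty(O),\quad g\in C_c^\infty(\mathbb R^3\setminus0),$$
and write $g_t=e^{-i\omega t}g$.

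**Proposition 4.1.** For large $T$ and $T\le t\le(1+\eta)T$,
$$\|e^{iHt}J_t\Theta-e^{iHT}J_T\Theta\|\le CT^{-\mu}.$$

The proof occupies this section. Set
$$n_0=3N+2,\qquad\delta=\frac1{20(n_0+2)},\qquad\sigma=T^{-1+\delta},\qquad\Lambda=\sigma^{-12}.$$
We write $X\lesssim Y$ if $X\le C_\varepsilon T^\varepsilon Y$ for every $\varepsilon>0$. *Negligible* means $O(T^{-n})$ for every $n$, uniformly in the other variables.

Let $\psi(p)=|0\rangle\otimes\bigotimes_j\psi^{\sigma,\Lambda}_{j,p_j}\in\mathcal G$. From now on $E_\sigma$ and $\Sigma_\sigma$ denote the sums over the particles. By (3.3), all photons in $\psi$ have $\sigma\le|k|\le2\Lambda$, and $\|\mathcal N^n\psi\|\lesssim1$ for all $n$.

### 4.1 Localization

Let $\varphi(k)$ be either $\omega-k\cdot w$ with $|w|\le1-c$, or $k\cdot w$ with $c\le|w|\le2$. Let $b$ have fixed bounded support and satisfy $|\partial^nb|\le C_n|k|^{a-3-n}$ with $a>0$. By integration by parts, the dyadic shell $|k|\asymp\rho$ contributes $O(\rho^a(1+\rho t)^{-n})$ to $\int be^{it\varphi}$. Hence
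$$\int be^{it\varphi}dk=O(t^{-a}),\qquad\text{and}\qquad\int s_\sigma be^{it\varphi}dk\ \text{ is negligible}.\tag{4.1}$$

Call a possibly vector-valued function $b(k)$ *localized* if $\|1_{|y|\ge\eta T}\,b\|$ is negligible. By Plancherel, this holds if $\|\partial^nb\|_{L^2}\lesssim T^a\sigma^{-n}$ with $a$ independent of $n$. So $v_j^{\sigma,\Lambda}$ and $s_\sigma f_{j,u_j}$ are localized.

The same is true of $a(k)\psi_j=-v_j^{\sigma,\Lambda}(k)R(k)\psi_j$, and of its products with $k$ and $\omega$. Indeed, for $|k|\ge\sigma$, (3.2) and Lemma 2.1(a) show that $R(k)$ and $(p_j-k-P_f)R(k)$ have norm $\lesssim\sigma^{-1}$. Differentiating the resolvent then gives $\|\partial^nR(k)\|\lesssim\sigma^{-1-n}$.

Choose smooth real $\kappa_0,\dots,\kappa_N$, constant outside a compact set, with $\sum_j\kappa_j^2=1$ and $\kappa_j=1$ on $B(u_j^0,5\eta)$ for $j\ge1$. Put
$$B(e_0,\dots,e_N)=\sum_j\kappa_j(y/T)e_j,\qquad\text{so that } BB^*=1.$$
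If $x/T\in Q_4$ and $j\ge1$, then $\kappa_j(y/T)=1_{\mathcal C_j}(y)=1$ for $|y-x_j|\le\eta T$. Also $\mathcal C_j\subset\{|y|\le t-4\eta T\}$.

**Lemma 4.2.** Let $Y=e^{ip\cdot x}S_{x,t}\psi(p)$, which does not depend on $t$. For $x/T\in Q_4$, the vectors
$$(H^{\sigma,\Lambda}-E_\sigma(p))\Gamma(B)Y\qquad\text{and}\qquad(\Gamma(B)-\Gamma(B_{x,t}))Y$$
are negligible in $\mathcal F$. Here $H^{\sigma,\Lambda}$ acts as a differential operator in $x$.

*Proof.* Let $\iota_j:\mathfrak h\to\mathfrak h^{N+1}$ be the $j$-th inclusion. By the eigenvalue equations and (2.2), the first vector equals
$$\big(H_f\Gamma(B)-\Gamma(B)d\Gamma(\omega)\big)Y+\Gamma(B)\sum_j\Phi\big((B^*-\iota_j)e^{-ik\cdot x_j}v_j^{\sigma,\Lambda}\big)Y .$$
The last term is negligible because $v_j^{\sigma,\Lambda}$ is localized.

It remains to estimate $ZY$ for $Z=H_f\Gamma(B)-\Gamma(B)d\Gamma(\omega)$ and for $Z=\Gamma(B)-\Gamma(B_{x,t})$. Let $K=\omega B-B\omega$ in the first case and $K=B-B_{x,t}$ in the second. Both are uniformly bounded, the first by Fourier expansion of the $\kappa_j$. On the $n$-photon sector, $\|ZY_n\|\le n\|(K\otimes1)Y_n\|$. By Cauchy–Schwarz,
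$$\|ZY\|^2\le\|K\|\,\|\mathcal N^{3/2}Y\|\sum_{j\ge1}\big\|K\iota_j\,e^{-ik\cdot x_j}a(k)\psi_j\big\|_{L^2(dk)}.$$
The last sum is negligible by localization. In the first case, write $K\iota_j=(1-\kappa_j)\omega-\omega(1-\kappa_j)$ and use $\|\omega b\|=\|\nabla_yb\|$. ∎

### 4.2 Replacing $V(p)$ by $x/t$

Let $M(x,u)$ be an operator-valued symbol that is smooth in $u$ and supported in $u\in Q_2$. For a fixed $a$ put
$$[M]=\sup_{x,\,u,\ n\le n_0}\|\partial_u^nM(x,u)\langle\mathcal N\rangle^{-a}\|,$$
$$\mathrm{Op}(M)A(x)=(2\pi)^{-3N/2}\int e^{ip\cdot x-itE(p)}M(x,V(p))A(p)\,dp .$$
Call $A\in C_c^1(O;\mathcal G)$ *admissible* if $\sup_p\|\langle\mathcal N\rangle^nA\|\lesssim1$ for all $n$, and $\|\nabla A\|_{L^2}\lesssim\sigma^{-1/2}$.

**Lemma 4.3.** We have $\|\mathrm{Op}(M)A\|\le C[M]\,\|\langle\mathcal N\rangle^aA\|$. For admissible $A$,
$$\|\mathrm{Op}(M)A-M(x,x/t)\,\mathcal U_tA\|\lesssim[M]\,T^{-1/4}.$$

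*Proof.* Write $M(x,u)=\int\hat M(x,\nu)e^{i\nu\cdot u}d\nu$. Then $\|\hat M(x,\nu)\langle\mathcal N\rangle^{-a}\|\le C[M]\langle\nu\rangle^{-n_0}$, and
$$\mathrm{Op}(M)A=\int\hat M(x,\nu)\,\mathcal U_t(e^{i\nu\cdot V}A)\,d\nu.$$
This gives the first bound. With $q=\nu/t$,
$$Z_\nu:=\mathcal U_t(e^{i\nu\cdot V}A)-e^{i\nu\cdot x/t}\,\mathcal U_tA=\mathcal U_t\Big[e^{i\nu\cdot V(p)}A(p)-e^{it(E(p)-E(p-q))}A(p-q)\Big].\tag{4.2}$$
Use $|e^{i\theta}-e^{i\theta'}|^2\le2|\theta-\theta'|$ and Lemma 2.2(b). This gives
$$\|Z_\nu\|\lesssim|q|\sigma^{-1/2}+t^{1/2}|q|\lesssim|\nu|T^{-1/2}.$$
Since $\|\langle\mathcal N\rangle^{2a}Z_\nu\|\lesssim1$, interpolation gives $\|\langle\mathcal N\rangle^aZ_\nu\|\lesssim|\nu|^{1/2}T^{-1/4}$. Now integrate over $\nu$. ∎

The amplitudes $h\psi$ and $(p_j-P_f^{(j)})h\psi$ are admissible, where $P_f^{(j)}$ acts on the $j$-th factor. The gradient bounds follow from (3.11) and Lemma 2.1(a). For the moments of $A=(p_j-P_f^{(j)})\psi$, note that $\|A\|\lesssim1$ and $\|\langle\mathcal N\rangle^{nm}A\|\lesssim\Lambda$. Hölder's inequality then gives $\|\langle\mathcal N\rangle^nA\|\lesssim\Lambda^{1/m}$ for every $m$.

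### 4.3 The soft field and the Coulomb phase

Let $u\in Q_2$ and $x/T\in Q_4$. Put
$$\alpha_t(u)=\sum_jf_{j,u_j}\big(e^{-i\omega t}-(1-s_\sigma)e^{-itk\cdot u_j}\big),\qquad\mathcal W_t(u)=e^{i\gamma(u)\log t}\,W(\alpha_t(u))W(g_t).$$
Both $\|\partial_u^n\alpha_t\|$ and $\|\partial_u^n\partial_t\alpha_t\|$ are $\lesssim(\sigma T)^n$. Moreover,
$$(\omega-i\partial_t)\alpha_t=-\sum_j(1-s_\sigma)v_je^{-itk\cdot u_j}.$$
So for large $T$, (2.1) gives
$$\mathcal W_t^*(H^{0,\Lambda}-i\partial_t)\mathcal W_t=H^{\sigma,\Lambda}-i\partial_t-\Sigma_\sigma(u)+\mathcal L_t(x,u),\tag{4.3}$$
where
$$\mathcal L_t=\sum_j\Phi\big((1-s_\sigma)v_j(e^{-ik\cdot x_j}-e^{-itk\cdot u_j})\big)+\ell_t,$$
$$\ell_t=\frac{\gamma(u)}t+\Sigma_\sigma(u)+\sum_j\operatorname{Re}\big\langle2v_je^{-ik\cdot x_j}-(1-s_\sigma)v_je^{-itk\cdot u_j},\ \alpha_t+g_t\big\rangle .$$

**Lemma 4.4.** We have $\|\partial_u^n\mathcal L_t\,\langle\mathcal N\rangle^{-1/2}\|\le C_n\sigma(\sigma T)^n$. At $x=tu$, $\mathcal L_t$ is a scalar of size $O(t^{-1-\mu})$.

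*Proof.* Write $\alpha_t+g_t=(1-s_\sigma)\beta_t+e^{-i\omega t}(s_\sigma F_u+g)$. By (4.1), the pairing of the second summand with $v_je^{-ik\cdot x_j}$ is negligible, as are its $u$-derivatives. Every other integral, and the field term, involves only $|k|\le2\sigma$. These terms are $O(\sigma)$, and each $u$-derivative costs at most a factor $C\sigma T$. This proves the first claim.

At $x=tu$ the field term vanishes, and the diagonal terms without time dependence cancel $\Sigma_\sigma$. The remaining terms that contain $s_\sigma$ or $g$ are negligible by (4.1). Up to negligible terms, therefore,
$$\ell_t=\frac{\gamma(u)}t+\sum_{i,j}\int v_jf_{i,u_i}\cos\big(t(\omega-k\cdot u_j)\big)dk-\sum_{i\ne j}\int v_jf_{i,u_i}\cos\big(tk\cdot(u_i-u_j)\big)dk .$$
By (4.1), replacing $\chi_i\chi_j$ by $\lambda_i\lambda_j$ costs $O(t^{-1-\mu})$.

After this replacement, the radial integral in the first sum is a multiple of
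$$\int_0^\infty(1-s(\rho))\cos\big(\rho t(1-\hat k\cdot u_j)\big)d\rho,\qquad\hat k=k/|k|.$$
This is the Fourier transform of an even $C_c^\infty$ function, so it is negligible.

In the second sum, put $z=t(u_i-u_j)$ and symmetrize under $k\to-k$. Each term becomes
$$\frac{\lambda_i\lambda_j}2\int\frac{(1-s)\,e^{ik\cdot z}}{k^2-(k\cdot u_i)^2}\,dk=\frac{\pi^2\lambda_i\lambda_j}{\sqrt{|z|^2-|u_i\times z|^2}}+\text{negligible}.$$
Here we used $\int e^{ik\cdot z}k^{-2}dk=2\pi^2/|z|$ after a linear change of variables. The part containing $s$ is the Fourier transform of a smooth symbol, so it decays rapidly. The sum over $i\ne j$ equals $\gamma(u)/t$ and cancels the first term. ∎

### 4.4 Proof of Proposition 4.1

Choose $\zeta\in C_c^\infty(Q_2)$ equal to $1$ on $Q_1$, and $\vartheta\in C_c^\infty(Q_4)$ equal to $1$ on $Q_3$. Then $\vartheta(x/T)=1$ near the support of $\zeta(x/t)$. Define
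$$M_0=\zeta(u)\,\mathcal W_t(u)\,\Gamma(B)S_{x,t},\qquad M=\vartheta(x/T)M_0,\qquad\Psi_t=\mathrm{Op}(M)(h\psi).$$
Take $a=n_0+1$. By (2.1), $[M_0]\lesssim T^{\delta n_0}$.

For fixed $p$, the integrand of $\Psi_t$ is compactly supported in $x$, belongs to $D(H_0)$, and is $C^1$ in $t$. So Duhamel's formula can be applied to it and then integrated over $p$.

**Step 1: $\Psi_t$ almost solves the equation.** By (4.3), $(H^{0,\Lambda}-i\partial_t)\Psi_t$ is a sum of four terms.

1. *The term containing $(H^{\sigma,\Lambda}-E_\sigma)\Gamma(B)Y$.* It is negligible pointwise by Lemma 4.2, and it is supported in a set of volume $O(T^{3N})$.

2. *The term $\mathrm{Op}(M)[(E_\sigma-\Sigma_\sigma(V)-E)h\psi]$.* By Lemma 4.3 and (3.11), its norm is $\lesssim T^{\delta n_0}\sigma^{5/4}$.

3. *The term with symbol $\vartheta\zeta\,\mathcal W_t\mathcal L_t\Gamma(B)S_{x,t}$.* By Lemmas 4.3 and 4.4, its norm is at most $CT^{-1-\mu}$ plus a quantity $\lesssim\sigma T^{\delta n_0-1/4}$.

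4. *The commutator of $-\frac12\Delta_x$ with $\vartheta(x/T)$.* It consists of symbols $T^{-n}(\partial^n\vartheta)(x/T)M_0$ with $n=1,2$, applied to admissible amplitudes. These symbols vanish at $u=x/t$. By Lemma 4.3 the norm is $\lesssim T^{-1+\delta n_0-1/4}$.

By the choice of $\delta$, each quantity bounded with $\lesssim$ above is $\lesssim T^{-6/5}$. Hence
$$\|(H^{0,\Lambda}-i\partial_t)\Psi_t\|\le CT^{-1-\mu},\qquad\|e^{-i(t-T)H^{0,\Lambda}}\Psi_T-\Psi_t\|\le CT^{-\mu}.\tag{4.4}$$

**Step 2: removing $\Lambda$.** Lemma 4.3 gives $\|\partial_t\Psi_t\|\lesssim T^{\delta n_0}$. So $\|(H^{0,\Lambda}+c_*)\Psi_T\|\le CT^{1/2}$ by (4.4).

Let $R_\Lambda$ and $R_\infty$ be the resolvents of $H^{0,\Lambda}$ and $H$ from Lemma 2.1. Differentiating $e^{-i\tau H}R_\infty R_\Lambda e^{-i(r-\tau)H^{0,\Lambda}}$ in $\tau$ gives, for $0\le r\le T$,
$$\|(e^{-irH}-e^{-irH^{0,\Lambda}})R_\Lambda^2\|\le(2+r)\|R_\infty-R_\Lambda\|\le CT\sigma^4\le CT^{-2}.$$
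Split $\Psi_T$ spectrally at $H^{0,\Lambda}+c_*=T$. Each part contributes $O(T^{-1/2})$ to $(e^{-irH}-e^{-irH^{0,\Lambda}})\Psi_T$. So the second bound in (4.4) holds with $H$ in place of $H^{0,\Lambda}$.

**Step 3: $\|\Psi_t-J_t\Theta\|\le CT^{-\mu}$.** Put $\mathbf W(u)=W(g)\otimes\bigotimes_jW(s_\sigma f_{j,u_j})$. By Theorem 1,
$$\Theta\otimes\phi=\mathbf W(V)h\psi+O(\sigma^{1/4}).$$
Apply Lemma 4.3 to the symbols $\zeta\mathbf W$ and $M$. With $u=x/t$, and up to errors $O(T^{-\mu})$,
$$J_t\Theta=\zeta(u)e^{i\gamma(u)\log t}\,W(\beta_t)G_{x,t}\mathbf W(u)\,\mathcal U_t(h\psi),$$
$$\Psi_t=\zeta(u)e^{i\gamma(u)\log t}\,W(\alpha_t)W(g_t)\Gamma(B)S_{x,t}\,\mathcal U_t(h\psi).$$
It suffices to show that the two operators in front of $\mathcal U_t$ agree on $\psi(p)$ up to a negligible error.

Put $b_0=g_t$, $b_j=s_\sigma f_{j,u_j}e^{-ik\cdot x_j}$ for $j\geq1$, and $b=\sum_{j\ge1}b_j$. Then $S_{x,t}\mathbf W(u)=W(b_0,\dots,b_N)S_{x,t}$. Each $b_j$ has negligible norm outside $\mathcal C_j$. For $j\ge1$ this is localization, and for $j=0$ it is (4.1). So $(b_0,\dots,b_N)$ differs negligibly from $B_{x,t}^*(b+g_t)$. By (2.2) and Lemma 4.2,
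$$G_{x,t}\mathbf W(u)\psi=W(b+g_t)\Gamma(B)S_{x,t}\psi+\text{negligible}.$$

Finally, $\beta_t+b=\alpha_t$. The phases $\operatorname{Im}\langle b,g_t\rangle$ and $\operatorname{Im}\langle\beta_t,b\rangle$ are negligible by (4.1), because the only non-oscillating terms are real. So $W(\beta_t)W(b+g_t)$ equals $W(\alpha_t)W(g_t)$ up to a negligible phase.

Steps 1–3 prove the proposition. ∎

## 5. Proof of Theorem 2

By time reversal it suffices to treat $t\to+\infty$.

**Existence.** Sum Proposition 4.1 along the times $T(1+\eta)^n$. This shows that $e^{iHt}J_t\Theta$ converges for the vectors $\Theta$ of Section 4. The sets $O$ cover $\mathcal P$ up to a null set, and coherent vectors are total in $\mathcal F$. So these $\Theta$ are total in $L^2(\mathcal P;\mathcal F)$. Since $\|J_t\|\le1$, the strong limit exists.

**Two asymptotic facts.** Let $Z:\mathcal V\to\mathcal B(\mathcal G)$ be bounded and strongly continuous, and let $A\in L^2(\mathcal P;\mathcal G)$. Then
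$$(1_{\mathcal V}Z)(x/t)\,\mathcal U_tA-\mathcal U_t(Z(V)A)\to0.\tag{5.1}$$
Indeed, (4.2) tends to zero for each fixed $A$ and $\nu$, by dominated convergence. Fourier inversion gives (5.1) for scalar $Z\in C_c^\infty(\mathcal V)$. In particular, $\mathcal U_tA$ concentrates where $x/t$ lies in compact subsets of $\mathcal V$. For $A=h\otimes\xi$, approximate $Z(u)\xi$ on such sets by finite sums $\sum_i\zeta_i(u)\xi_i$. Density gives the general case.

Next, let $e\in\mathfrak h$. The norm of $e^{-ik\cdot x_j}e$ outside $\mathcal C_j$ tends to zero, and so does the norm of $e^{-i\omega t}e$ outside $\mathcal C_0$. Both limits are locally uniform in $x/t\in\mathcal V$. The second follows from (4.1) and density. Second quantization and (2.2) then give the following strong limits, locally uniformly in $x/t$:
$$G_{x,t}^*G_{x,t}\to1,\tag{5.2}$$
$$W(e^{-i\omega t}d)\,G_{x,t}-G_{x,t}(W(d)\otimes1)\to0,\tag{5.3}$$
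$$e^{-iz\cdot P_f}G_{x-z,t+r}-G_{x,t}(\Gamma(e^{-i\theta})\otimes1)\to0.\tag{5.4}$$
Here $x-z=(x_j-z)_j$, and (5.3) is uniform for $d$ in compact subsets of $\mathfrak h$. By (5.1) and approximation of $A$ by finite sums of product vectors, these relations can be applied to $\mathcal U_tA$.

**(a), (b).** By (5.1) and (5.2), $\|J_t\Theta\|\to\|\Theta\otimes\phi\|=\|\Theta\|$. This is (a). Part (b) is (5.1) for scalar $Z$.

**(c).** We have
$$W(g_t)W(\beta_t)=e^{-2i\operatorname{Im}\langle g_t,\beta_t\rangle}W(\beta_t)W(g_t),$$
and $\langle g_t,\beta_t(u)\rangle\to\langle g,F_u\rangle$ by (4.1). Now apply (5.3) and (5.1).

**(d).** We have $e^{-i(rH+z\cdot P)}\Omega_+\Theta=\lim_te^{iHt}e^{-iz\cdot P}J_{t+r}\Theta$. Put $u=x/t$ and $u'=(x-z)/(t+r)=u+O(1/t)$. The Coulomb phases at $(u',t+r)$ and $(u,t)$ differ by $O(t^{-1}\log t)$.

With $d_u=(e^{-i\theta}-1)F_u\in\mathfrak h$,
$$e^{-ik\cdot z}\beta_{t+r}(u')=\beta_t(u)+e^{-i\omega t}d_u+O(t^{-1}\log t)\quad\text{in }\mathfrak h.$$
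Also $\|\beta_t\|^2=O(\log t)$, and (4.1) gives
$$\operatorname{Im}\langle\beta_t(u),e^{-i\omega t}d_u\rangle\to-\int F_u^2\sin\theta\,dk.$$
Hence $W(e^{-ik\cdot z}\beta_{t+r}(u'))$ may be replaced by
$$e^{-i\int F_u^2\sin\theta\,dk}\,W(\beta_t(u))\,W(e^{-i\omega t}d_u).$$
The error tends to zero uniformly on unit vectors of bounded photon number. This suffices because $G_{x,t}$ preserves photon number. Finally,
$$(\mathcal U_{t+r}A)(x-z)=\mathcal U_t\big[e^{-i(rE+z\cdot\sum_j p_j)}A\big](x).$$
Applying (5.4), (5.3) and (5.1) gives (d). ∎
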